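\documentclass[11pt, letterpaper]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\cusp}{\mathrm{cusp}}
\newcommand{\lift}{\mathrm{lift}}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Norm}{N}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rec}{rec}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\tr}{tr}

\newtheorem{tm}{Theorem}[section]
\newtheorem{lemma}[tm]{Lemma}

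\theoremstyle{definition}
\newtheorem{definition}[tm]{Definition}
\newtheorem{remark}[tm]{Remark}

\renewcommand{\theenumi}{\roman{enumi}}

\title[Counting Bianchi groups with genuine cohomology]
{Counting Bianchi groups with genuine cuspidal cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Rahm and \c{S}eng\"un \cite{RS} found by computer that a Bianchi group $\SL_2(\OO_K)$ only rarely has cuspidal cohomology that is not explained by base change or automorphic induction.  We show that such \emph{genuine} cohomology, with trivial coefficients, occurs for at least a constant times $X^{11/24}$ of the imaginary quadratic fields~$K$ of absolute discriminant at most~$X$.  The classes come from quadratic points on the Atkin--Lehner quotient of the Shimura curve of discriminant~$6$.  We parametrize suitable points by the weighted projective plane $\P(6,3,2)$, attach automorphic representations to them using work of Caraiani and Newton \cite{CN}, and count the fields that arise.
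\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be an imaginary quadratic field with ring of integers $\OO_K$ and discriminant~$d_K$.  The cuspidal cohomology
$$
H_K=H^1_\cusp(\SL_2(\OO_K),\C)
$$
can be identified with the space of Bianchi cusp forms of weight~$2$ and level one over~$K$.  Some of these forms are twists of base changes of classical modular forms, and some are induced from Hecke characters of quadratic extensions of~$K$.  Finis, Grunewald and Tirao \cite{FGT} determined the dimension of the subspace $H_K^\lift$ spanned by these two kinds of forms (see Definition~\ref{def:lift}).  Forms outside this subspace are called \emph{genuine}.  No formula for the dimension of $H_K$ is known, and one would like to know how often genuine forms exist.

We measure this by the function
$$
N(X)=\#\{K\text{ imaginary quadratic}\mid |d_K|\le X\text{ and }H_K\ne H_K^\lift\}.
$$
Our main result is the following lower bound; Theorem~\ref{thm:final} is a version that specifies the fields.

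\begin{tm}
\label{thm:intro}
We have
$$
N(X)\gg X^{11/24}\quad\text{as }X\to\infty.
$$
\end{tm}

The fields we obtain have the form $\Q(\sqrt{-\Delta(a,b,c)})$, where
\begin{equation}
\label{eq:heron}
\Delta(a,b,c)=(a+b^2+c^3)(-a+b^2+c^3)(a-b^2+c^3)(a+b^2-c^3).
\end{equation}
By Heron's formula, this is $16$ times the square of the area of a triangle with sides $a$, $b^2$ and~$c^3$.

The examples of genuine forms of level one that we have found in the literature were all discovered by computer.  Scheutzow \cite{Scheutzow} studied one over $\Q(\sqrt{-643})$.  Rahm and \c{S}eng\"un \cite{RS} examined $186$ fields and found $H_K\ne H_K^\lift$ for eight of them, namely those with
$$
|d_K|\in\{223,407,415,455,571,643,1003,1051\}.
$$
They note that their data do not suffice to formulate a quantitative statement about the occurrence of genuine forms.  Berger, Demb\'el\'e, Pacetti and \c{S}eng\"un \cite{BDPS} later matched the forms over $\Q(\sqrt{-223})$ with an abelian surface.

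Infinitely many imaginary quadratic fields have long been known to admit an elliptic curve with everywhere good reduction; see Setzer \cite{Setzer}.  The curves in \cite{Setzer} have rational $j$-invariant, so they do not give genuine forms.

Schembri \cite{Schembri} gave examples of genuine Bianchi newforms attached to abelian surfaces with quaternionic multiplication.  These have non-trivial level.  We use surfaces of the same kind, but ours are defined over an unramified extension of~$K$ and are only required to be isogenous to their conjugates over~$K$.

Several steps of the proof adapt known ideas.  Ramification in the fibres of a branched cover is controlled as in the work of Beckmann \cite{Beckmann} and of Darmon and Granville \cite{DG}.  Quadratic polynomials taking perfect power values underlie the constructions of large class groups by Yamamoto \cite{Yamamoto} and Craig \cite{Craig}, and Takeshi \cite{Takeshi} obtained elliptic curves with everywhere good reduction by prescribing the minimal polynomial of the $j$-invariant.  Our modularity argument follows the one given for elliptic curves by Caraiani and Newton \cite{CN}, which builds on work of Allen, Khare and Thorne \cite{AKT}.  The descent to~$K$ is Ribet's method for $\Q$-curves \cite{Ribet}.

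\begin{remark}
The construction depends only on the point $(a:b:c)$ of the weighted projective plane $\P(6,3,2)$.  The numerator of the exponent $11/24$ is the sum of the weights, and the denominator is the weighted degree of~$\Delta$.
\end{remark}

\begin{remark}
We do not prove any upper bound for $N(X)$.  In Section~\ref{sec:future} we give a heuristic reason to expect that no other Shimura curve over~$\Q$ leads to a larger exponent by this method.
\end{remark}

\section{Genuine cohomology classes}

Let $F$ be an imaginary CM field.  By a \emph{cuspidal representation of weight~$0$} over~$F$ we mean a cuspidal automorphic representation of $\GL_2(\A_F)$ whose Archimedean component has the infinitesimal character of the trivial representation.

Let $\pi$ be such a representation over an imaginary quadratic field~$K$.  The restriction of $\pi_\infty$ to $\SL_2(\C)$ is the principal series $\sigma$ unitarily induced from $z\mapsto(z/|z|)^2$, and there is an isomorphism
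$$
H_K\cong\Hom_{\SL_2(\C)}\bigl(\sigma,L^2_\cusp(\SL_2(\OO_K)\backslash\SL_2(\C))\bigr);
$$
see \cite[\S1]{FGT}.  Hence every vector $\xi$ in the finite part of~$\pi$ that is fixed by $\SL_2(\widehat\OO_K)$ determines an element of~$H_K$.  This element sends a smooth vector $u\in\pi_\infty$ to the restriction of the automorphic form $u\otimes\xi$ to $\SL_2(\C)$.  We write $H_K(\pi)$ for the subspace of $H_K$ obtained in this way.

\begin{definition}
\label{def:lift}
We call $\pi$ \emph{lifted} if it is a twist of a base change from~$\Q$ or is automorphically induced from a quadratic extension of~$K$.  The subspace $H_K^\lift$ is the sum of the $H_K(\pi)$ with $\pi$ lifted.
\end{definition}

If $\pi$ is unramified at a prime~$\fp$, with Satake parameters $\alpha$ and~$\beta$, we put
$$
\tau_\fp(\pi)=\frac{(\alpha+\beta)^2}{\alpha\beta}.
$$

\begin{lemma}
\label{lemma:criterion}
Let $\pi$ be a cuspidal representation of weight~$0$ over~$K$ that is not lifted.  Suppose that for every finite place~$v$, the representation $\pi_v$ is the twist of an unramified representation by a character of~$K_v^\times$.  Then $H_K\ne H_K^\lift$.
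\end{lemma}

\begin{proof}
For each finite place~$v$, the spherical vector of an unramified twist of $\pi_v$ is a vector $\xi_v\in\pi_v$ fixed by $\SL_2(\OO_v)$.  Let $\omega\in H_K(\pi)$ be the class determined by $\xi=\bigotimes_v\xi_v$.

We first show $\omega\ne0$.  The different of~$K$ is principal, so there is a character $\psi$ of $K\backslash\A_K$ having conductor $\OO_v$ at every finite place~$v$.  The $\psi_v$-Whittaker function of $\xi_v$ is then non-zero at the identity.  Since $\GL_2(\C)=\C^\times\SL_2(\C)$, it follows that for $u\ne0$ there exists $g\in\SL_2(\C)$ with
$$
\int_{K\backslash\A_K}(u\otimes\xi)
\left(\begin{pmatrix}1&x\\0&1\end{pmatrix}g\right)\psi(-x)\,dx\ne0.
$$
Because $\A_K=K+(\C\times\widehat\OO_K)$, this integral depends only on the restriction of $u\otimes\xi$ to $\SL_2(\C)$.  Therefore $\omega\ne0$.

By strong approximation for $\SL_2$, the double coset of $\operatorname{diag}(\varpi_\fp,\varpi_\fp^{-1})$ under $\SL_2(\OO_\fp)$ defines an operator on~$H_K$ for every prime~$\fp$ with uniformizer~$\varpi_\fp$.  If $\pi'$ is unramified at~$\fp$, this operator acts on $H_K(\pi')$ by the scalar
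$$
\Norm(\fp)\tau_\fp(\pi')-\Norm(\fp)-1.
$$
Suppose $\omega\in H_K^\lift$.  This space is a finite sum of spaces $H_K(\pi')$ with $\pi'$ lifted, so one of these $\pi'$ satisfies $\tau_\fp(\pi')=\tau_\fp(\pi)$ for almost all~$\fp$.  In other words, $\pi$ and $\pi'$ have the same adjoint lift almost everywhere.  By a theorem of Ramakrishnan \cite[Theorem~4.1.2]{Ramakrishnan}, this implies that $\pi$ is a twist of~$\pi'$.  Then $\pi$ is lifted, a contradiction.
\end{proof}

\section{The Shimura curve of discriminant 6}

We collect some standard facts, for which we refer to \cite{Buzzard}, \cite[\S3.1]{Elkies}, \cite{Jordan} and~\cite{Ohta}.  For a field $F$ of characteristic~$0$, we write $G_F$ for its absolute Galois group.

Let $B$ be the quaternion algebra over~$\Q$ ramified exactly at $2$ and~$3$, and let $\RR$ be a maximal order in~$B$.  A \emph{QM surface} over~$F$ is an abelian surface $A$ over~$F$ together with an embedding $\RR\to\End_F(A)$.  For a prime $\ell\ge5$, the Tate module $T_\ell A$ is the sum of two copies of a representation
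$$
\rho_{A,\ell}\colon G_F\longrightarrow\GL_2(\Z_\ell)
$$
with cyclotomic determinant.  We denote its reduction modulo~$\ell$ by $\bar\rho_{A,\ell}$.  The $\RR$-linear endomorphisms of $A$ over~$\bar F$ form either $\Z$ or an imaginary quadratic order.  If $F$ is a number field, then $A$ has potentially good reduction everywhere, and the characteristic polynomials of Frobenius elements under $\rho_{A,\ell}$ at good places not dividing~$\ell$ are rational and independent of~$\ell$.

Let $C$ be the coarse moduli space of QM surfaces.  It is a smooth, projective, geometrically connected curve over~$\Q$.  By a theorem of Jordan \cite[Theorem~1.1]{Jordan}, a point of $C(F)$ is represented by a QM surface over~$F$ if and only if $F$ splits~$B$.

The Atkin--Lehner group $W\cong(\Z/2\Z)^2$ acts faithfully on~$C$ over~$\Q$.  Its non-trivial elements send $A$ to $A/A[\fm]$, where $\fm$ is the two-sided ideal of~$\RR$ of reduced norm $m\in\{2,3,6\}$.  The group $A[\fm]$ has order~$m^2$.  The curve $C/W$ is uniformized by the triangle group of signature $(2,4,6)$.  We identify it with $\P^1_\Q$ by the coordinate~$t$ taking the values $0$, $1$ and~$\infty$ at the elliptic points of orders $2$, $4$ and~$6$, respectively.  As $C\to\P^1$ is unramified elsewhere, Kummer theory gives $e_0,e_1\in\Q^\times$ such that
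\begin{equation}
\label{eq:kummer}
\Q(C)=\Q\bigl(t,\sqrt{e_0t},\sqrt{e_1(t-1)}\bigr).
\end{equation}
In particular, every point of~$C$ above $0$, $1$ or~$\infty$ is fixed by a non-trivial element of~$W$.  Let $C^\circ$ be the complement of these points.

For $\ell\in\{5,7\}$, let $C_\ell$ be the curve over~$\Q$ classifying QM surfaces~$A$ with an $\RR$-linear isomorphism $\RR/\ell\RR\to A[\ell]$.  Over $C^\circ$, the morphism $C_\ell\to C$ is a torsor under $\GL_2(\F_\ell)/\{\pm1\}$, with geometric monodromy group $\SL_2(\F_\ell)/\{\pm1\}$.  If $x\in C^\circ(F)$ is represented by $A$ over~$F$, then the fibre above~$x$ is the torsor given by $\bar\rho_{A,\ell}$ modulo~$\pm1$.  The composite morphism
$$
\phi_\ell\colon C_\ell\longrightarrow C\longrightarrow\P^1
$$
has ramification indices $2$, $4$ and~$6$ above $0$, $1$ and~$\infty$, respectively, and is \'etale elsewhere.

\section{Local conditions on fibres}

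Throughout this section, $F$ is a finite extension of $\Q_p$ with normalized valuation $\ord$.  We call a finite \'etale $F$-scheme \emph{unramified} if inertia acts trivially on its geometric points.

\begin{definition}
\label{def:good}
An element $t\in F\setminus\{0,1\}$ is \emph{good} if $\phi_\ell^{-1}(t)$ is unramified for each $\ell\in\{5,7\}$ different from~$p$.  For $m\in\{3,5\}$, we say that $t$ is \emph{of type~$m$} if it is good and the following hold:
\begin{enumerate}
\item $F=\Q_p$ and $p\equiv1\pmod5$;
\item the four points of $C$ above~$t$ are rational over~$F$;
\item all orbits of Frobenius on $\phi_5^{-1}(t)$ have length~$m$.
\end{enumerate}
\end{definition}

\begin{remark}
\label{remark:open}
By Krasner's lemma, the isomorphism class of the fibre of a finite \'etale cover above an $F$-point is locally constant.  Being good and being of type~$m$ are therefore open conditions on~$t$.
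\end{remark}

The following lemma is a special case of the results of \cite{Beckmann}; compare \cite[\S3]{DG}.

\begin{lemma}
\label{lemma:tame}
There is a finite set $S_0$ of primes, containing $2$, $3$, $5$ and~$7$, with the following property.  If $p\notin S_0$ and $t\in F\setminus\{0,1\}$ satisfies
$$
2\mid\max\{\ord(t),0\},\quad
4\mid\max\{\ord(t-1),0\},\quad
6\mid\max\{\ord(1/t),0\},
$$
then $t$ is good.
\end{lemma}

\begin{proof}
First suppose $\ord(t)\ge0$ and $\ord(t-1)=0$.  We map the scheme $U=\Spec\Z[y,(y^2-1)^{-1}]$ to $\P^1$ by $y\mapsto y^2$.  By Abhyankar's lemma, the normalization of $C_\ell\times_{\P^1}U_\Q$ is finite \'etale over~$U_\Q$.  It extends to a finite \'etale cover of $U[1/n]$ for some even integer $n>0$ independent of $F$ and~$t$.  Assume $p\nmid n$.  As $\ord(t)$ is even, $F'=F(\sqrt t)$ is unramified over~$F$, and $\sqrt t$ is a point of $U[1/n]$ over the ring of integers of~$F'$.  The fibre of our cover at this point is finite \'etale with generic fibre $\phi_\ell^{-1}(t)_{F'}$.  Hence $\phi_\ell^{-1}(t)$ is unramified.

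If $\ord(t-1)>0$, we argue in the same way with $\Spec\Z[y,(y^4-1)^{-1}]$ and the map $y\mapsto1-y^4$.  If $\ord(t)<0$, we use $\Spec\Z[y,(y^6-1)^{-1}]$ and $y\mapsto y^{-6}$, taking $n$ divisible by~$6$.
\end{proof}

At the primes in~$S_0$ we will approximate a CM point.  We write $M=\Q(\sqrt{-19})$.  This field has class number one, the primes $2$ and~$3$ are inert in it, and $5$ is split.

\begin{lemma}
\label{lemma:CM}
There is a point $x_0\in C^\circ(M)$ such that $t(x_0)$ is good in every non-Archimedean completion of~$M$.
\end{lemma}

\begin{proof}
Let $E_0$ be an elliptic curve over~$M$ with $\End_M(E_0)=\OO_M$.  The field $M$ embeds in~$B$, and all maximal orders of~$B$ are conjugate, so we may embed $\OO_M$ in~$\RR$.  Then $\RR$ is a free right $\OO_M$-module of rank~$2$, and
$$
A_0=\RR\otimes_{\OO_M}E_0\cong E_0^2
$$
is a QM surface over~$M$.  Let $x_0\in C(M)$ be its moduli point.

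The $\RR$-linear endomorphisms of~$A_0$ over~$\Qbar$ are the scalars $\alpha\in\OO_M$, and $\alpha$ has degree $\Norm(\alpha)^2$.  Since $\OO_M$ has no element of norm $2$, $3$ or~$6$, no non-trivial element of~$W$ fixes~$x_0$.  Thus $x_0\in C^\circ(M)$.

At a place not dividing~$\ell$, inertia acts on $T_\ell E_0$ through $\OO_M^\times=\{\pm1\}$; see \cite[Theorem~6]{ST}.  The four points of $C$ above $t(x_0)$ are represented by QM surfaces that are $M$-isogenous to~$A_0$.  Inertia therefore acts on their $\ell$-torsion through $\{\pm1\}$, and so acts trivially on $\phi_\ell^{-1}(t(x_0))$.
\end{proof}

\begin{lemma}
\label{lemma:types}
For every sufficiently large prime $p\equiv1\pmod5$, the field $\Q_p$ contains elements of type~$3$ and elements of type~$5$.
\end{lemma}

\begin{proof}
After inverting finitely many primes, the covers $C_5\to C\to\P^1$ restrict to finite \'etale covers of $\P^1\setminus\{0,1,\infty\}$ over the integers.  For $p$ large, the reduction modulo~$p$ of the torsor over~$C^\circ$ has geometric monodromy group $\SL_2(\F_5)/\{\pm1\}$.  Its arithmetic monodromy group is the same, because the determinant is cyclotomic and $p\equiv1\pmod5$.

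Let $m\in\{3,5\}$.  By the Chebotarev theorem for curves over finite fields, for $p$ large there is a point of $C^\circ(\F_p)$ whose Frobenius class has order~$m$.  We lift it to a point $x\in C^\circ(\Z_p)$ by Hensel's lemma.  Then $t(x)$ and $t(x)-1$ are units, so $t(x)$ is good by Lemma~\ref{lemma:tame}.  The four points $wx$ with $w\in W$ are rational over~$\Q_p$.  They are represented by QM surfaces over~$\Q_p$ related by isogenies of degree prime to~$5$, so their Frobenius classes all have order~$m$.  Hence $t(x)$ is of type~$m$.
\end{proof}

\section{Quadratic points attached to triangles}

To a triple $(a,b,c)$ we attach the polynomial
$$
f_{a,b,c}=c^6z^2-(c^6+a^2-b^4)z+a^2.
$$
Its values at $0$ and~$1$ are $a^2$ and~$b^4$, and its discriminant is $-\Delta(a,b,c)$, with $\Delta$ as in~\eqref{eq:heron}.  For integers $a$, $b$, $c$ with $abc\,\Delta(a,b,c)\ne0$, we write
$$
K_{a,b,c}=\Q[z]/(f_{a,b,c}),
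$$
and we denote the image of~$z$ in this quadratic \'etale algebra by $t_{a,b,c}$.  We drop the subscripts when the triple is understood.  Note that
\begin{equation}
\label{eq:norms}
\Norm(t)=(a/c^3)^2\quad\text{and}\quad\Norm(t-1)=(b^2/c^3)^2.
\end{equation}

\begin{lemma}
\label{lemma:class}
There exist distinct primes $q_1,q_2\notin S_0$, a positive integer $Q$ whose prime divisors lie in $S=S_0\cup\{q_1,q_2\}$, and a residue class $\Omega\subseteq\Z^3$ modulo~$Q$ such that every $(a,b,c)\in\Omega$ has the following properties:
\begin{enumerate}
\item We have $abc\,\Delta\ne0$, and for $p\in S$ the integer $\ord_p\Delta$ does not depend on the triple.
\item For $p\in S_0$, we have $K\otimes\Q_p\cong M\otimes\Q_p$, and $t$ is good at the places above~$p$.
\item The prime $q_1$ splits in~$K$, and $t$ is of type~$3$ at one place above~$q_1$ and of type~$5$ at the other.
\item The prime $q_2$ splits in~$K$, and $t$ is of type~$3$ at both places above~$q_2$.
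\end{enumerate}
\end{lemma}

\begin{proof}
We choose $q_1$ and~$q_2$ as in Lemma~\ref{lemma:types}.  For each $p\in S$ we now choose a quadratic \'etale $\Q_p$-algebra $K_p$ and an element $t_p\in K_p\setminus\Q_p$ such that $e_0t_p$ and $e_1(t_p-1)$ are squares in~$K_p^\times$.

For $p\in S_0$, we take $K_p=M\otimes\Q_p$ and let $t_p\notin\Q_p$ be close to the element $t(x_0)$ of Lemma~\ref{lemma:CM}.  For $p\in\{q_1,q_2\}$, we take $K_p=\Q_p\times\Q_p$ and let $t_p$ have distinct components of the types required in (iii) and~(iv).  Both choices are possible by \eqref{eq:kummer} and Remark~\ref{remark:open}, and the components of $t_p$ are good.

Taking norms, we find $r,s\in\Q_p^\times$ with $\Norm(t_p)=r^2$ and $\Norm(t_p-1)=s^2$.  The characteristic polynomial of~$t_p$ is then $z^2-(1+r^2-s^2)z+r^2$.  This equals $c_p^{-6}f_{a_p,b_p,c_p}$ for
$$
(a_p,b_p,c_p)=(rs^3\lambda^6,s^2\lambda^3,s\lambda^2),
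$$
and this triple lies in $\Z_p^3$ if $\lambda$ is a large power of~$p$.

The polynomial is separable because $t_p\notin\Q_p$.  Hence, if $(a,b,c)$ is $p$-adically close enough to $(a_p,b_p,c_p)$, then $abc\ne0$, the valuation of $\Delta(a,b,c)$ is finite and constant, and $f_{a,b,c}$ has a root in $K_p\setminus\Q_p$ close to~$t_p$.  This root defines an isomorphism $K\otimes\Q_p\to K_p$.  We conclude using Remark~\ref{remark:open} and the Chinese remainder theorem.
\end{proof}

We fix $S$, $Q$ and $\Omega$ for the rest of the paper.

\begin{definition}
\label{def:admissible}
A triple $(a,b,c)\in\Omega$ is \emph{admissible} if $\Delta(a,b,c)>0$ and $p^2\nmid\Delta(a,b,c)$ for all primes $p\notin S$.
\end{definition}

For an admissible triple, $K=\Q(\sqrt{-\Delta})$ is an imaginary quadratic field.

\begin{lemma}
\label{lemma:everywhere}
If $(a,b,c)$ is admissible, then $t$ is good at every finite place of~$K$.
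\end{lemma}

\begin{proof}
By Lemma~\ref{lemma:class}, we only have to consider a place $v$ above a prime $p\notin S$.  By Gauss's lemma we can write
$$
f_{a,b,c}=(\beta_1z-\alpha_1)(\beta_2z-\alpha_2)
$$
with $\alpha_i,\beta_i\in\OO_v$ and $t=\alpha_1/\beta_1$.  Then
\begin{gather*}
\alpha_1\alpha_2=a^2,\quad
(\alpha_1-\beta_1)(\alpha_2-\beta_2)=b^4,\quad
\beta_1\beta_2=c^6,\\
(\alpha_1\beta_2-\alpha_2\beta_1)^2=-\Delta.
\end{gather*}
If $p\nmid abc$, then $t$ and $t-1$ are units at~$v$ and Lemma~\ref{lemma:tame} applies.

Now suppose $p\mid abc$.  We have $\Delta\equiv-(b^4-c^6)^2\pmod{a^2}$, and $\Delta$ is symmetric in $a$, $b^2$ and~$c^3$.  Thus $-\Delta$ is a square modulo~$p^2$, and since $p^2\nmid\Delta$ we get $p\nmid\Delta$.  The vectors $(\alpha_1,\beta_1)$ and $(\alpha_2,\beta_2)$ are therefore linearly independent modulo~$v$.  In each of the three products above, at least one factor is then a unit, so
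\begin{gather*}
\ord_v\alpha_1\in\{0,2\ord_va\},\quad
\ord_v(\alpha_1-\beta_1)\in\{0,4\ord_vb\},\\
\ord_v\beta_1\in\{0,6\ord_vc\}.
\end{gather*}
Moreover, at most one of these three valuations is positive.  Again Lemma~\ref{lemma:tame} applies.
\end{proof}

We call a representation $\bar\rho\colon G_F\to\GL_2(\F_5)$ of the Galois group of a number field \emph{decomposed generic} if there is a prime $q\ne5$, completely split in~$F$, such that at every place above~$q$ the representation is unramified and the ratio of the two Frobenius eigenvalues is different from $q^{\pm1}$.

\begin{lemma}
\label{lemma:surface}
Let $(a,b,c)$ be admissible, let $L=K(\sqrt{e_0t},\sqrt{e_1(t-1)})$, and let $x\in C(L)$ be a point above~$t$.  Then $L$ is a compositum of quadratic fields, $L/K$ is unramified, and $q_1$ and~$q_2$ split completely in~$L$.  The point $x$ is represented by a QM surface $A$ over~$L$ such that:
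\begin{enumerate}
\item for $\ell\in\{5,7\}$ and every finite place $w\nmid\ell$, the image of inertia at~$w$ under $\rho_{A,\ell}$ lies in $\{\pm1\}$;
\item $\bar\rho_{A,5}$ is unramified at the places above $q_1$ and~$q_2$, and the order of Frobenius in $\SL_2(\F_5)/\{\pm1\}$ at such a place is the type of~$t$ there;
\item $\bar\rho_{A,5}$ is surjective, and it is decomposed generic with $q=q_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $u\in K\setminus\Q$ has norm $r^2$ with $r\in\Q$, then
$$
(u+r)^2=u(u+\bar u+2r),
$$
so $u$ is a rational number times a square in~$K$.  By \eqref{eq:norms} this applies to $t$ and $t-1$.  Hence $L$ is a compositum of quadratic fields.  The point $x$ generates $L$ over~$K$, and it is the image of a point of $\phi_\ell^{-1}(t)$ for both values of~$\ell$.  Lemma~\ref{lemma:everywhere} therefore shows that $L/K$ is unramified.  The primes $q_1$ and~$q_2$ split completely by Lemma~\ref{lemma:class} and Definition~\ref{def:good}(ii).

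By Lemma~\ref{lemma:class}(ii), the primes $2$ and~$3$ are inert in~$K$.  Thus $L$ splits~$B$, and $x$ is represented by a QM surface $A$ over~$L$.  By Lemma~\ref{lemma:everywhere}, inertia at $w\nmid\ell$ acts on $A[\ell]$ through $\{\pm1\}$.  It acts on $T_\ell A$ through a finite group, and the kernel of $\GL_2(\Z_\ell)\to\GL_2(\F_\ell)$ is torsion-free.  This proves~(i).

We choose $d\in L^\times$ that has odd valuation at the places above $q_1q_2$ where $\bar\rho_{A,5}$ is ramified, and even valuation at the other places above~$q_1q_2$.  We replace $A$ by its quadratic twist by~$d$.  This preserves $x$ and~(i), and (ii) now follows from Definition~\ref{def:good}.

By (ii), the image of $\bar\rho_{A,5}$ contains elements of $\SL_2(\F_5)$ of orders $3$ and~$5$ modulo~$\pm1$.  No proper subgroup of $\SL_2(\F_5)$ has order divisible by~$15$, so the image contains $\SL_2(\F_5)$.  Since $5$ splits in~$K$, it is unramified in~$L$, and the determinant is surjective as well.  Finally, at a place above~$q_2$ the ratio of the Frobenius eigenvalues is a primitive cube root of unity, whereas $q_2\equiv1\pmod5$.  This proves~(iii).
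\end{proof}

\section{Automorphic representations attached to QM surfaces}

Let $F$ be an imaginary CM field, and let $\pi$ be a cuspidal representation of weight~$0$ over~$F$.  For a prime~$\ell$ and an isomorphism $\iota\colon\Qbar_\ell\to\C$, there is an associated semisimple representation $r_\iota(\pi)\colon G_F\to\GL_2(\Qbar_\ell)$ \cite{HLTT}.  We normalize it as in~\cite{CN}, so that a modular elliptic curve corresponds to the dual of its Tate module.  We write $\rec$ for the local Langlands correspondence in the matching normalization.  By a theorem of Varma \cite[Theorem~1]{Varma}, for $v\nmid\ell$ the Weil--Deligne representation of $r_\iota(\pi)|_{G_{F_v}}$ has the same semisimplification as $\iota^{-1}\rec(\pi_v)$.

We fix one isomorphism $\iota$ for $\ell=5$ and write $r(\pi)=r_\iota(\pi)$.  A representation of~$G_F$ is \emph{automorphic} if it is isomorphic to $r(\pi)$ for some cuspidal~$\pi$ of weight~$0$.  This property is preserved by twisting with characters of finite order.  We need the following two results.

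\begin{tm}[{Caraiani and Newton \cite[Theorems 6.1 and 5.2]{CN}}]
\label{thm:CN}
Let $F$ be an imaginary CM field, and let $\bar\rho\colon G_F\to\GL_2(\F_5)$ be surjective and decomposed generic, with cyclotomic determinant.
\begin{enumerate}
\item If $E$ is an elliptic curve over~$F$ with $E[5]\cong\bar\rho$, then $(V_5E)^\vee$ is automorphic.
\item Let $\rho\colon G_F\to\GL_2(\Z_5)$ be a continuous lift of~$\bar\rho$ with cyclotomic determinant, unramified almost everywhere, such that $\rho^\vee$ is potentially crystalline with Hodge--Tate weights $0$ and~$1$ at every place above~$5$.  Let $\pi$ be a cuspidal representation of weight~$0$ with trivial central character such that $r(\pi)$ reduces to~$\bar\rho^\vee$.  Suppose that for every $w\mid5$ the monodromy operator of\/ $\rec(\pi_w)$ is zero, and $r(\pi)$ is potentially ordinary at~$w$ if and only if $\rho^\vee$ is.  Then $\rho^\vee$ is automorphic.
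\end{enumerate}
\end{tm}

This is a special case of the cited theorems.  Their remaining conditions on~$\bar\rho$ follow from surjectivity: the restriction of $\bar\rho$ to $G_{F(\zeta_5)}$ is absolutely irreducible, and $\zeta_5$ has degree~$4$ over~$F$, so it does not lie in the field cut out by the projective representation.

\begin{tm}[{\cite[Proposition 6.5.13]{ACC}}]
\label{thm:basechange}
Let $F'/F$ be a soluble Galois extension of imaginary CM fields, and let $r\colon G_F\to\GL_2(\Qbar_5)$ be a continuous representation whose restriction to $G_{F'}$ is irreducible.  Then $r$ is automorphic if and only if $r|_{G_{F'}}$ is.  If $r\cong r(\pi)$ and $r|_{G_{F'}}\cong r(\pi')$, then for finite places $w\mid v$ the parameter $\rec(\pi'_w)$ is the restriction of\/ $\rec(\pi_v)$.
\end{tm}

For an elliptic curve~$A$, we let $\rho_{A,\ell}$ denote the representation on~$T_\ell A$.

\begin{lemma}
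\label{lemma:local}
Let $A$ be an elliptic curve or a QM surface over an imaginary CM field~$F$, with potentially good reduction at a place~$w$.  Suppose $\rho_{A,5}^\vee\cong r(\pi)$.  Then the monodromy operator of\/ $\rec(\pi_w)$ is zero.  If moreover $\rho_{A,\ell}$ is scalar on inertia at~$w$ for some $\ell\in\{5,7\}$ with $w\nmid\ell$, then $\rec(\pi_w)$ is scalar on inertia.
\end{lemma}

\begin{proof}
Let $\ell\in\{5,7\}$ with $w\nmid\ell$, and choose $\iota'\colon\Qbar_\ell\to\C$.  The Frobenius polynomials of~$A$ are rational and independent of the prime, so by the Chebotarev theorem $r_{\iota'}(\pi)$ is the semisimplification of $\rho_{A,\ell}^\vee$.  Varma's theorem now gives the second claim.  Together with Weil's bounds, it also shows that the two eigenvalues of a Frobenius element on $\rec(\pi_w)$ have the same absolute value.  If the monodromy operator were non-zero, their ratio would be $\Norm(w)^{\pm1}$.
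\end{proof}

\begin{lemma}
\label{lemma:modular}
In the situation of Lemma~\ref{lemma:surface}, the representation $\rho_{A,5}^\vee$ of~$G_L$ is automorphic.
\end{lemma}

\begin{proof}
We write $\rho=\rho_{A,5}$.  As $A$ has potentially good reduction, $\rho^\vee$ is potentially crystalline above~$5$ with Hodge--Tate weights $0$ and~$1$.

Let $E_1$ and $E_2$ be elliptic curves over~$\Q_5$ with good ordinary and good supersingular reduction, respectively.  Let $L_5$ be the Galois closure of $L(A[5])$ over~$\Q$.  We choose a finite Galois extension $\Lambda/\Q_5$ that contains the $5$-adic completions of~$L_5$ and over which $E_1[5]$ and $E_2[5]$ are rational.  By \cite[Lemma~4.1.2]{CHT}, there is a soluble Galois extension of~$\Q$ that is linearly disjoint from~$L_5$ and has prescribed Galois completions at finitely many places.  We take it to be totally real, completely split at~$q_2$, and with completion $\Lambda$ at~$5$.  Let $F$ be its compositum with~$L$.  Then $F$ is an imaginary CM field, $\bar\rho|_{G_F}$ is surjective and decomposed generic, and $\bar\rho$ is trivial on $G_{F_w}$ for every $w\mid5$.

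The curve classifying elliptic curves $E$ with a symplectic isomorphism $E[5]\cong\bar\rho|_{G_F}$ is an open subset of~$\P^1_F$, by a result of Shepherd-Barron and Taylor \cite[Lemma~1.1]{SBT}.  For each $w\mid5$, both $E_1$ and~$E_2$ give $F_w$-points of this curve.  We select $E_1$ if $\rho^\vee$ is potentially ordinary at~$w$, and $E_2$ otherwise.  By weak approximation there is an elliptic curve $E$ over~$F$ with $E[5]\cong\bar\rho|_{G_F}$ whose $j$-invariant is congruent, modulo each $w\mid5$, to that of the selected curve.  Then $E$ has potentially good reduction at~$w$, and $(V_5E)^\vee$ is potentially ordinary at~$w$ if and only if $\rho^\vee$ is.

By Theorem~\ref{thm:CN}(i), we have $(V_5E)^\vee\cong r(\pi_E)$ for some~$\pi_E$.  The central character of $\pi_E$ is trivial because $\det V_5E$ is cyclotomic, and its monodromy operators above~$5$ vanish by Lemma~\ref{lemma:local}.  Theorem~\ref{thm:CN}(ii) shows that $\rho^\vee|_{G_F}$ is automorphic, and Theorem~\ref{thm:basechange} gives the result over~$L$.
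\end{proof}

The next lemma is proved by the method of \cite[\S6]{Ribet}.

\begin{lemma}
\label{lemma:descent}
In the situation of Lemma~\ref{lemma:surface}, there are a continuous representation $r\colon G_K\to\GL_2(\Qbar_5)$ and a character $\chi$ of~$G_L$ of finite order with
$$
r|_{G_L}\cong\rho_{A,5}^\vee\otimes\chi.
$$
\end{lemma}

\begin{proof}
The only $\RR$-linear endomorphisms of $A$ over~$\Qbar$ are the integers.  Otherwise $\rho_{A,5}$ would have abelian image on a subgroup of index at most~$2$, contrary to Lemma~\ref{lemma:surface}(iii).

For $g\in G_K$, the point $gx$ lies above~$t$ and hence in the orbit~$Wx$.  There is therefore an $\RR$-linear isogeny $\mu_g\colon{}^g\!A\to A$ over~$\Qbar$.  We choose it to depend only on $g|_L$, with $\mu_g=1$ for $g\in G_L$.  The $\RR$-linear automorphisms $R(g)=\mu_g\circ g$ of $V_5A$ satisfy
$$
R(g)R(h)=\kappa(g,h)R(gh),\quad\text{where }
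\kappa(g,h)=\mu_g\circ{}^g\!\mu_h\circ\mu_{gh}^{-1}\in\Q^\times.
$$
The function $\kappa$ is a locally constant $2$-cocycle.  By a theorem of Tate \cite[Theorem~6.3]{Ribet}, the group $H^2(G_K,\Qbar^\times)$ vanishes for the trivial action.  Hence $\kappa(g,h)=\beta(g)\beta(h)\beta(gh)^{-1}$ for a locally constant function $\beta\colon G_K\to\Qbar^\times$.

After embedding $\Qbar$ in~$\Qbar_5$, we obtain a continuous representation $\beta^{-1}R$ on $V_5A\otimes\Qbar_5$.  It commutes with $\RR\otimes\Qbar_5\cong\mathrm{M}_2(\Qbar_5)$, so it is the sum of two copies of a two-dimensional representation.  Let $r$ be the dual of the latter.  As $\kappa$ is trivial on $G_L\times G_L$, the restriction $\chi=\beta|_{G_L}$ is a character of finite order, and it has the required property.
\end{proof}

\begin{tm}
\label{thm:genuine}
Let $(a,b,c)$ be an admissible triple, and let $K=K_{a,b,c}$.  Then $H_K\ne H_K^\lift$.
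\end{tm}

\begin{proof}
Let $L$, $A$, $r$ and $\chi$ be as in Lemmas \ref{lemma:surface} and~\ref{lemma:descent}.  The representation $r|_{G_L}$ is irreducible, and it is automorphic by Lemma~\ref{lemma:modular}.  By Theorem~\ref{thm:basechange}, we have $r\cong r(\pi)$ for a cuspidal representation $\pi$ of weight~$0$ over~$K$.  We verify the hypotheses of Lemma~\ref{lemma:criterion}.

Let $v$ be a finite place of~$K$, and let $w$ be a place of~$L$ above it.  Write $\rho_{A,5}^\vee\cong r(\Pi)$.  By Lemmas \ref{lemma:surface}(i) and~\ref{lemma:local}, the parameter $\rec(\Pi_w)$ has zero monodromy and is scalar on inertia.  By Theorem~\ref{thm:basechange}, the restriction of $\rec(\pi_v)$ to the Weil group of~$L_w$ is a twist of $\rec(\Pi_w)$.  As $L_w/K_v$ is unramified, $\rec(\pi_v)$ also has zero monodromy and is scalar on inertia.  The character by which inertia acts is invariant under conjugation by Frobenius, so it extends to the Weil group of~$K_v$.  It follows that $\pi_v$ is a twist of an unramified representation.

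Suppose $\pi$ is automorphically induced.  Then $r\cong r\otimes\eta$ for a non-trivial quadratic character~$\eta$, so $r$ is induced from a character and has soluble image.  This contradicts the surjectivity of~$\bar\rho_{A,5}$.

Suppose $\pi$ is a twist of a base change.  Then $\tau_\fp(\pi)=\tau_{\bar\fp}(\pi)$ for almost all split primes~$\fp$.  Let $\gamma\in G_\Q$ be a complex conjugation.  By the Chebotarev theorem, the continuous function
$$
\tau(g)=\frac{(\tr r(g))^2}{\det r(g)}
$$
satisfies $\tau(g)=\tau(\gamma g\gamma^{-1})$ for all $g\in G_K$.  On $G_L$ we have $\tau=(\tr\rho_{A,5})^2/\det\rho_{A,5}$.  Let $g\in G_L$ be a Frobenius element at a place above~$q_1$ where $t$ is of type~$3$.  Then $\gamma g\gamma^{-1}\in G_L$ is a Frobenius element at a place where $t$ is of type~$5$.  By Lemma~\ref{lemma:surface}(ii), their images in $\SL_2(\F_5)$ have traces $\pm1$ and~$\pm2$, respectively.  Thus
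$$
\tau(g)\equiv1\quad\text{and}\quad\tau(\gamma g\gamma^{-1})\equiv4\pmod5,
$$
a contradiction.  Hence $\pi$ is not lifted.
\end{proof}

\begin{remark}
The representations $\pi$ do not come from elliptic curves, even up to twist and extension of the base field.  Otherwise Faltings's isogeny theorem would make $A$ geometrically isogenous to the square of an elliptic curve.  As $B$ does not embed in $\mathrm{M}_2(\Q)$, that curve would have complex multiplication, which we excluded in the proof of Lemma~\ref{lemma:descent}.
\end{remark}

\section{Fields of bounded discriminant}

For $T\ge1$, let $\mathcal{B}(T)$ be the set of triples $(a,b,c)$ of positive integers with
$$
2T^6<a\le3T^6,\quad T^6<b^2\le2T^6,\quad 2T^6<c^3\le3T^6.
$$
The variables $a$, $b$ and~$c$ run through intervals of lengths proportional to $T^6$, $T^3$ and~$T^2$, so $\#\mathcal{B}(T)\asymp T^{11}$ as $T\to\infty$.  On $\mathcal{B}(T)$ we have $0<c^3-b^2<a<b^2+c^3$, so all four factors in \eqref{eq:heron} are positive.  From the identity
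\begin{equation}
\label{eq:squares}
\Delta=(2b^2c^3)^2-(a^2-b^4-c^6)^2
\end{equation}
we obtain $0<\Delta\le144\,T^{24}$.

\begin{lemma}
\label{lemma:sieve}
The proportion of admissible triples in $\mathcal{B}(T)$ tends to a positive limit as $T\to\infty$.
\end{lemma}

\begin{proof}
Up to sign, the factors of $\Delta$ are the four numbers $a\pm b^2\pm c^3$.  Let $p\notin S$.  If $p^2\mid\Delta$, then $p^2$ divides one factor or $p$ divides two.  In the second case $p$ divides their difference.  Thus, for some choice of signs, one of the following holds:
\begin{enumerate}
\item $a\equiv\pm b^2\pm c^3\pmod{p^2}$;
\item $a\equiv\pm b^2\pm c^3\pmod p$ and $p\mid bc(b^2-c^3)(b^2+c^3)$.
\end{enumerate}
The last divisibility holds for $O(p)$ pairs $(b,c)$ modulo~$p$.  The proportion $\nu_p$ of triples modulo~$p^2$ with $p^2\mid\Delta$ is therefore $O(p^{-2})$.  Moreover $\nu_p<1$, because $\Delta(1,0,0)=-1$.

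Let $Z\ge1$.  We bound the number of triples in $\mathcal{B}(T)$ satisfying (i) or~(ii) for some prime $p>Z$.  In case~(i) we have $p\le3T^3$, and the number of triples is
$$
\ll T^5\sum_{Z<p\le3T^3}\Bigl(\frac{T^6}{p^2}+1\Bigr)\ll\frac{T^{11}}Z+T^8.
$$
In case~(ii) we have $p\le5T^6$, so for given $b$, $c$ and~$p$ there are $O(T^6/p)$ values of~$a$.  A prime $p\le T^2$ occurs for $O(T^5/p)$ pairs $(b,c)$.  For each pair there are only $O(1)$ primes $p>T^2$, since $bc(b^4-c^6)$ is a non-zero integer of size $O(T^{17})$.  The number of triples in case~(ii) is therefore
$$
\ll\sum_{Z<p\le T^2}\frac{T^{11}}{p^2}+T^5\cdot\frac{T^6}{T^2}\ll\frac{T^{11}}Z+T^9.
$$
Membership of $\Omega$ and the conditions at the primes $p\le Z$ outside~$S$ are congruence conditions with coprime moduli.  Letting first $T$ and then $Z$ tend to infinity, we find the limit $Q^{-3}\prod_{p\notin S}(1-\nu_p)$, which is positive.
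\end{proof}

\begin{lemma}
\label{lemma:collisions}
For every $\epsilon>0$, the number of pairs of distinct triples in $\mathcal{B}(T)$ with the same value of~$\Delta$ is $O_\epsilon(T^{10+\epsilon})$.
\end{lemma}

\begin{proof}
For a triple $(a,b,c)$ we write
$$
n=2b^2c^3,\quad m=b^4+c^6,\quad y=a^2-m,
$$
and we define $n'$, $m'$, $y'$ similarly for $(a',b',c')$.  By \eqref{eq:squares}, the two triples have the same value of~$\Delta$ if and only if
$$
(y-y')(y+y')=n^2-n'^2.
$$
There are $O(T^{10})$ choices for $(b,c,b',c')$.  We fix one and show that it extends to $O_\epsilon(T^\epsilon)$ pairs of distinct triples.

If $n\ne n'$, the divisor bound leaves $O_\epsilon(T^\epsilon)$ possibilities for $(y,y')$, and these determine $(a,a')$.  If $n=n'$, then $y=\pm y'$, that is,
$$
a^2+a'^2=m+m'\quad\text{or}\quad a^2-a'^2=m-m'.
$$
The first equation has $O_\epsilon(T^\epsilon)$ solutions, and so does the second if $m\ne m'$.  In the remaining case we have $a=a'$, $m=m'$ and $n=n'$.  Since $m\pm n=(c^3\pm b^2)^2$ and $c^3>b^2$, the two triples are then equal.
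\end{proof}

\begin{tm}
\label{thm:final}
Let $\mathcal{K}$ be the set of fields $\Q(\sqrt{-\Delta(a,b,c)})$ with $(a,b,c)$ admissible in the sense of Definition~\ref{def:admissible}.  Then $H_K\ne H_K^\lift$ for every $K\in\mathcal{K}$, and
$$
N(X)\ge\#\{K\in\mathcal{K}\mid|d_K|\le X\}\gg X^{11/24}
\quad\text{as }X\to\infty.
$$
\end{tm}

\begin{proof}
The first claim is Theorem~\ref{thm:genuine}.  By Lemmas \ref{lemma:sieve} and~\ref{lemma:collisions}, for large~$T$ the polynomial $\Delta$ takes $\gg T^{11}$ different values on the admissible triples in~$\mathcal{B}(T)$.  By Lemma~\ref{lemma:class}(i), each of these values is the product of one fixed positive integer and a positive squarefree integer.  Different values therefore give different fields.  These fields satisfy
$$
|d_K|\le4\Delta\le576\,T^{24},
$$
and we conclude by taking $T=(X/576)^{1/24}$.
\end{proof}

\section{Future work}
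\label{sec:future}

The following argument is only a heuristic.  Consider a compact quotient of genus~$0$ of a Shimura curve over~$\Q$, with elliptic points of orders $m_1,\ldots,m_k$.  There are about $Y^3$ quadratic divisors of height at most~$Y$, and they typically have discriminant about~$Y^2$.  The analogue of the condition in Lemma~\ref{lemma:tame} at the $i$-th elliptic point should hold with probability about $Y^{1/m_i-1}$.  This suggests the exponent
$$
\frac12\Bigl(3-\sum_{i=1}^k\Bigl(1-\frac1{m_i}\Bigr)\Bigr),
$$
which is $1/3$ for $C$ and $11/24$ for~$C/W$.  Among the arithmetic Fuchsian groups coming from quaternion algebras over~$\Q$, the triangle group $(2,4,6)$ has the smallest covolume, so it maximizes this expression.  We do not know whether $11/24$ is the true growth exponent of $N(X)$, or even whether $N(X)=o(X)$.

The group $\GL_2(\OO_K)$ splits $H_K$ into a plus space and a minus space, and the genuine forms in the tables of \cite{RS} occur in both.  We have not determined how our classes are distributed between the two.  Nor have we computed the residue class~$\Omega$; doing so would turn Theorem~\ref{thm:genuine} into an explicit list of fields.

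\end{document}
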